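\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[margin=2.7cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\newcommand{\pp}{\mathbb{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\CM}{\mathrm{CM}}
\newcommand{\Out}{\mathrm{Out}}
\newcommand{\MC}{\mathrm{MaxCut}}
\newcommand{\MB}{\mathrm{MinBis}}
\newcommand{\vep}{\varepsilon}
\newcommand{\one}{\mathbf{1}}

\begin{document}

\title[The Zdeborov\'a--Boettcher conjecture]{The Zdeborov\'a--Boettcher conjecture fails\\ for random cubic graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Abstract}
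We study ground states of the Ising model on the $d$-regular configuration model, with random signs on the edges and with the magnetization fixed at zero. Zdeborov\'a and Boettcher conjectured that the ground state energy per vertex does not depend on the proportion of positive signs. In particular, the maximum cut and the minimum bisection of a random regular graph should add up to the number of edges, up to $o(n)$. We prove that this is false for $d=3$ and for $d=4$. The prediction breaks down as soon as the proportion of positive signs exceeds the ferromagnetic critical value of the unconstrained model. For every $d\ge5$ we reach the same conclusion under the hypothesis that this ferromagnetic transition is continuous. The proof shows that, just above the critical value, a ground state can be balanced by local moves that cost no energy.

\medskip
{\em Keywords}: Ising model, configuration model, minimum bisection, maximum cut, spin glass.

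\section{Motivation and results}

The ferromagnetic Ising model on sparse random graphs is well understood when the magnetization is free. Dembo and Montanari \cite{DM} computed its quenched pressure. Can, Giardin\`a, Giberti and van der Hofstad \cite{CGGH} computed the annealed pressure on the configuration model, by finding the expected weight of a cut with prescribed sides and then optimizing over the sides. On regular graphs the two pressures agree \cite{Can}.

Much less is known about the quenched model when the sizes of the two sides are prescribed. At zero magnetization and zero temperature this is the {\em minimum bisection} problem. Physicists have long held that on a random regular graph this constraint turns the ferromagnet into a spin glass, with exactly the ground state energy of the model with fair random signs \cite{MP,WS}. Zdeborov\'a and Boettcher \cite{ZB} made this a precise conjecture, and supported it by cavity arguments and by simulations for $3\le d\le10$. Its best known form states that a random $d$-regular graph $G_n$ on $n$ vertices satisfies
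\begin{equation}\label{zb}
\MC(G_n)+\MB(G_n)=\frac{dn}{2}+o(n).
\end{equation}
See \cite{Ban} for a recent account of the problem.

Several rigorous results point in the direction of \eqref{zb}. Dembo, Montanari and Sen \cite{DMS} proved it up to an error $o(\sqrt d)\,n$ as $d\to\infty$. Gheissari, Perkins and Yap \cite{GPY}, using results of Coja-Oghlan, Loick, Mezei and Sorkin \cite{CLMS}, proved its positive temperature version up to the reconstruction threshold. The maximum bisection is studied by Huang \cite{Huang} and by Aronow and Lopatto \cite{ArL}. For cubic graphs the predicted minimum bisection is close to $0.114n$, while Lichev and Mitsche \cite{LM} place it between $0.103295n$ and $0.139822n$.

In this paper we disprove \eqref{zb} for $d=3$ and $d=4$, without computing either term. The main ingredients are the following.
\begin{itemize}
\item[$\rhd$] An exact identity, valid in degrees three and four, shows that the cavity fields are symmetric at the ferromagnetic critical value.
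\item[$\rhd$] In the local limit, the ground states are the solutions of a 2-SAT formula on the tree. The optimality of the spin glass state bounds the number of long implications in this formula.
\item[$\rhd$] A positive fraction of the spins can be flipped at no cost, and these spins can cancel the magnetization of all the others.
\end{itemize}
We make no assumption on the form of replica symmetry breaking.

\subsection{Configuration model}
Fix $d\ge3$. Give $d$ half-edges to each of $n$ vertices and pair the half-edges uniformly at random, leaving one unpaired if $dn$ is odd. We denote the resulting multigraph by $\CM_n(d)$. For even $dn$ it is simple with probability bounded away from zero, and given this event it is a uniform $d$-regular graph \cite{Wor}.

\subsection{Ising model with biased signs}
Let $s\in[-1,1]$, and give the edges i.i.d.\ signs $J_e\in\{\pm1\}$ with mean $s$. Signs with mean zero are called {\em fair}. The {\em energy} of $\sigma\in\{\pm1\}^n$ is
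\[
H(\sigma)=\sum_{e=uv}J_e\sigma_u\sigma_v .
\]
An edge is {\em satisfied} if its term equals $1$, and a {\em ground state} is a maximizer of $H$. We call $\sigma$ {\em balanced} if $|\sum_v\sigma_v|\le1$. Put
\[
f_n(s)=\E\Big[\max_\sigma H(\sigma)\Big],\qquad b_n(s)=\E\Big[\max_{\sigma\text{ balanced}}H(\sigma)\Big].
\]
For even $n$ and $G_n=\CM_n(d)$,
\begin{equation}\label{cuts}
\E[\MC(G_n)+\MB(G_n)]=\frac{dn}{2}-\frac{b_n(1)-f_n(-1)}{2}.
\end{equation}

The spin glass energy $\varphi=\lim_n f_n(0)/n$ exists, see Section \ref{sec-int}. The general conjecture of \cite{ZB} is that $b_n(s)/n\to\varphi$ for all $s$. Write
\[
\underline\varphi(s)=\liminf_{n\to\infty}\frac{f_n(s)}{n},\qquad
\overline\varphi(s)=\limsup_{n\to\infty}\frac{f_n(s)}{n},
\]
and define the {\em critical value} of the unconstrained model by
\[
s_c=\max\{s\in[0,1]\colon \underline\varphi(s)=\varphi\}.
\]
We will see that $s_c<1$. This transition was studied with the cavity method in \cite{CKR}.

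\subsection{Results for degrees three and four}

\begin{theorem}[Maximum cut and minimum bisection]\label{thm-main}
Let $d\in\{3,4\}$, and let $G_n$ be $\CM_n(d)$ or the uniform simple $d$-regular graph. There are $\vep>0$ and an infinite set of even integers along which
\[
\pp\Big(\MC(G_n)+\MB(G_n)\le\Big(\frac d2-\vep\Big)n\Big)\longrightarrow1 .
\]
In particular, \eqref{zb} is false for $d=3$ and $d=4$.
\end{theorem}

The next theorem locates the point where the general conjecture breaks down.

\begin{theorem}[Critical value of the balanced model]\label{thm-crit}
Let $d\in\{3,4\}$. If $0\le s\le s_c$, then $\liminf_n b_n(s)/n=\varphi$. If $s_c<s\le1$, then
\begin{equation}\label{gain}
\limsup_{n\to\infty}\frac{b_n(s)}{n}>\varphi .
\end{equation}
\end{theorem}

\subsection{Results for general degrees}
The restriction on $d$ enters in one step of the proof. It can be replaced by a hypothesis on the unconstrained model.

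\begin{theorem}[Continuous transitions]\label{thm-gen}
Let $d\ge5$, and assume that
\begin{equation}\label{cont}
\overline\varphi(s)-\varphi=o(s-s_c)\qquad\text{as }s\searrow s_c .
\end{equation}
Then the conclusions of Theorems \ref{thm-main} and \ref{thm-crit} hold for $d$.
\end{theorem}

\subsection{Discussion}\leavevmode

\smallskip
\noindent{\bf Where the prediction goes wrong.} The argument in \cite{ZB} assumes that, on a regular graph, zero magnetization forces the cavity fields to have a symmetric law. With couplings $\pm1$, however, a ground state contains many small clusters that can be flipped at no cost. Informally, the other spins can then order slightly, and gain energy, while these clusters restore the balance.

\smallskip
\noindent{\bf Positive temperature.} At inverse temperature $\beta$, the quantity $\beta^{-1}\log Z$ is within $n\beta^{-1}\log2$ of the maximal energy. Hence, for $d\in\{3,4\}$ and all large $\beta$, the pressures of the balanced ferromagnet and of the antiferromagnet are not asymptotically equal. The agreement found in \cite{GPY} therefore does not extend to all temperatures.

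\smallskip
\noindent{\bf What is not proved.} We expect \eqref{cont} to hold for all $d$, but we have no proof. Our argument uses compactness and gives no value for $\vep$. It also gives the gap only along a subsequence, which is enough to refute the conjecture. Convergence of $b_n(1)/n$, which we neither prove nor use, would extend Theorem \ref{thm-main} to all even $n$.

\smallskip
\noindent{\bf Organization of the paper.} Section \ref{sec-int} collects standard interpolation estimates. In Section \ref{sec-cav} we construct a cavity limit at $s_c$ and prove that it is symmetric. In Section \ref{sec-tree} we describe its ground states on the tree. In Section \ref{sec-bal} we balance a ground state of the finite graph and prove the three theorems.

\section{Interpolation estimates}\label{sec-int}

We write $C$ for constants that depend only on $d$. Switching two edges, or changing one sign, changes $H$ by at most $4$. By Azuma's inequality, the balanced and the unconstrained maximum therefore have sub-Gaussian fluctuations with variance at most $Cn$ \cite{Wor}. Similarly $|f_{n+1}(s)-f_n(s)|\le C$, $|b_{n+1}(s)-b_n(s)|\le C$ and $|f_n'(s)|\le dn/2$.

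The following lemma is the usual basis of the interpolation method \cite{FL,PT}.

\begin{lemma}[Adding one edge]\label{lem-edge}
Let $W$ be a real function of finitely many spins, and put $\Delta^a_{uv}=\max(W+a\sigma_u\sigma_v)-\max W$. For $a>0$, the matrices with entries
\[
a-\Delta^{-a}_{uv},\qquad 2a-\Delta^a_{uv}-\Delta^{-a}_{uv},\qquad \Delta^a_{uv}-\Delta^{-a}_{uv}
\]
are positive semidefinite. The same holds if all maxima are restricted to a fixed nonempty set of configurations.
\end{lemma}

\begin{proof}
Let $\langle\cdot\rangle$ be the average with weights proportional to $e^{\beta W}$. Then
\[
\Delta^{\pm a}_{uv}=a+\lim_{\beta\to\infty}\beta^{-1}\log\big(1\pm\tanh(\beta a)\langle\sigma_u\sigma_v\rangle\big).
\]
Expand the logarithm. The entrywise powers of $(\langle\sigma_u\sigma_v\rangle)_{u,v}$ are positive semidefinite by Schur's theorem.
\end{proof}

\begin{lemma}[Monotonicity in the bias]\label{lem-mono}
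If $s\le s'$, then $f_n(s)\le f_n(s')+C\sqrt n$ and $b_n(s)\le b_n(s')+C\sqrt n$.
\end{lemma}

\begin{proof}
Delete $k=\lceil\sqrt n\rceil$ random edges, which changes the maxima by at most $k$. Change the mean of the remaining signs from $s$ to $s'$, one edge at a time. Given the other edges, the current edge is a uniform pair among at least $2k$ unpaired half-edges. The matrix $\Delta^1-\Delta^{-1}$, indexed by these half-edges, is positive semidefinite with diagonal $2$. Its off-diagonal entries thus have average at least $-2/(2k-1)$. Sum over the edges.
\end{proof}

\begin{lemma}[Merging two pairings]\label{lem-merge}
Consider finitely many spins with an arbitrary energy function, and $m$ half-edges attached to them, divided into two groups. Add edges with fair signs, either by pairing all half-edges uniformly, or by pairing each group uniformly. The expected maximal energy in the first case is at least that in the second, minus $C\sqrt{m\log(2+m)}$.
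\end{lemma}

\begin{proof}
This is the interpolation inequality of Salez \cite{Sal}, in the form given in \cite[Section 4]{Huang}. It holds for any function of the pairing with the following two properties. First, one edge changes the function by at most $1$. Second, when at least $k\ge2$ half-edges remain in each group, the mean increment from a uniform edge between the groups is at least the average of the mean increments from a uniform edge inside each group, minus $2/k$. The first property is clear. The second holds because $1-\frac12(\Delta^1+\Delta^{-1})$ is positive semidefinite with entries in $[0,1]$.
\end{proof}

By Lemma \ref{lem-merge}, $f_n(0)$ is superadditive up to $O(n^{2/3})$, so $\varphi$ exists. With fair signs each $H(\sigma)$ is a sum of at most $dn/2$ independent fair signs. The bound on the maximum of $2^n$ sub-Gaussian variables gives
\begin{equation}\label{frus}
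\varphi\le\sqrt{d\log2}<d/2 .
\end{equation}
The function $\underline\varphi$ is continuous and nondecreasing, and $\underline\varphi(1)=d/2$. Hence $s_c$ is well defined, $s_c<1$, and $\underline\varphi(s)>\varphi$ for $s>s_c$.

\section{The cavity limit at the critical value}\label{sec-cav}

From now on, either $d\in\{3,4\}$, or $d\ge5$ and \eqref{cont} holds. We fix $s^*\in(s_c,1]$ and suppose that
\begin{equation}\label{hyp}
\limsup_{n\to\infty}b_n(s^*)/n\le\varphi .
\end{equation}
This will lead to a contradiction in Section \ref{sec-bal}. The construction in this section is a zero temperature form of the cavity scheme of Aizenman, Sims and Starr \cite{ASS}. Related invariance properties for diluted models appear in \cite{Pan,CP}.

\subsection{A smoothed model}
List all functions $\{\pm1\}^k\to\mathbb Q$, $k\ge1$, as $\phi_1,\phi_2,\dots$, where $\phi_1$ is the zero function of one spin. If $\phi_i$ has $k$ arguments, an {\em object of type $i$} consists of $k$ vertices with $d-1$ half-edges each, and it adds $\phi_i$ of their spins to the energy. Objects of type $1$ are called {\em cavities}.

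The model $\cG_j(s,t)$ has a Poisson$(t)$ number of {\em ordinary} vertices with $d$ half-edges, and independent Poisson$(j)$ numbers of objects of each type $i\le j$. All half-edges are paired uniformly, and the signs have mean $s$. Let $g_j(s,t)$ be the expected maximal energy.

Let $\Lambda_j$ be the sum of $2dk+\max|\phi_i|$ over all objects. Its law does not depend on $(s,t)$. Deleting the objects and pairing the loose half-edges uniformly gives a configuration model on the ordinary vertices, and changes all energies by at most $\Lambda_j$. In particular, $g_j(s,t)=f_{\lfloor t\rfloor}(s)+O(\sqrt t)$ for fixed $j$.

Take $\eta_j\searrow0$ with $I_j=[s_c+\eta_j,s_c+2\eta_j]\subset(s_c,s^*]$. Since $\underline\varphi(s_c+\eta_j)>\varphi$, Lemma \ref{lem-mono} and \eqref{hyp} allow us to choose $n_j\ge j$ such that $\E[\Lambda_j]\le n_j^{1/4}$ and
\begin{equation}\label{gap}
f_n(s)-b_n(s)\ge j\sqrt n\qquad\text{for all }s\in I_j\text{ and }n\ge n_j/2 .
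\end{equation}
We call a sequence $(s_j,t_j)\in I_j\times[n_j,\infty)$ {\em admissible}, and write $\cG_j=\cG_j(s_j,t_j)$. We first consider an arbitrary admissible sequence.

The Poisson numbers give the following {\em stability}. Shifting the number of ordinary vertices, and the numbers of objects of finitely many fixed types, by fixed amounts changes the law of $\cG_j$ by $o(1)$ in total variation. Suppose we delete a fixed number of random edges or cavities, or balls of fixed radius around random ordinary vertices. With probability $1-o(1)$ the deleted part is a forest, and the half-edges left loose belong to distinct ordinary vertices. These vertices become cavities. Hence what remains is, up to $o(1)$ in total variation, a copy of $\cG_j$ with uniformly chosen cavities marked.

Choose $k$ distinct cavities of $\cG_j$ at random. For $\tau\in\{\pm1\}^k$, take the maximal energy with their spins fixed to $\tau$, and subtract the unrestricted maximum. This function takes values in $[-2dk,0]$. Along a subsequence it converges in law for every $k$. We obtain random functions $\cE_k$ on $\{\pm1\}^k$ with $\max\cE_k=0$. The family is exchangeable, and $\cE_k$ is the maximum of $\cE_{k+1}$ over the last spin. We call it the {\em landscape}, and we drop the index $k$.

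\subsection{Gadgets and positivity}
A {\em gadget} $A$ is a real function of finitely many cavity spins and finitely many further spins, called internal. One internal spin is the {\em root}. Put
\[
\mu(A)=\E\big[\max(\cE+A)\big],
\]
where the maximum is over all spins. We use four operations, and different gadgets always receive different cavities.
\begin{itemize}
\item $A\oplus B$ is the sum of $A$ and $B$ on disjoint sets of spins.
\item $AB$ is obtained from $A\oplus B$ by identifying the two roots.
\item $\bar A$ is obtained from $A$ by reversing the root spin.
\item $Q_aA$ has a new root, joined to the old one by an edge with coupling $a$.
\end{itemize}
We extend the product, the bar, $Q_a$ and $\mu$ linearly to formal real combinations of gadgets. These form a commutative algebra, whose unit $1$ is a root with the zero function. The {\em mass} of an element is the sum of its coefficients. A {\em mixture} is an element of mass one with nonnegative coefficients. We have
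\begin{equation}\label{sym}
\mu(\bar X)=\mu(X),\qquad \mu(X\,Q_aY)=\mu(Y\,Q_aX).
\end{equation}

Let $h_a$ be a root with the function $a\sigma$. Let $c_\pm$ be a root joined to one cavity by an edge of sign $\pm1$. Put
\[
Q=\tfrac12(Q_1+Q_{-1}),\quad x=\tfrac12(c_++c_-),\quad \delta=\tfrac{s_c}{2}(c_+-c_-),\quad z=x+\delta,\quad \kappa=z^{d-1}.
\]
Thus $x$ is an edge with a fair sign, $z$ is an edge whose sign has mean $s_c$, $\bar x=x$ and $\bar\delta=-\delta$. Finally, let $e_\pm=\E[\max(\cE\pm\tau_1\tau_2)]$ and $e(s)=\frac{1+s}2e_++\frac{1-s}2e_-$.

\begin{lemma}[Cavity identities]\label{lem-cav}
For all gadgets $A$ and $B$:
\begin{itemize}
\item[(a)] $\mu(A\oplus B)=\mu(A)+\mu(B)$;
\item[(b)] $\mu(A\,Q_{\pm1}\kappa)=\mu(Ac_\pm)+\mu(\kappa)$ and $\mu(\kappa c_\pm)=e_\pm+\mu(\kappa)$.
\end{itemize}
Moreover, along the subsequence,
\begin{equation}\label{deriv}
\partial_tg_j(s_j,t_j)\to\mu(z^d)-\frac d2e(s_c),\qquad t_j^{-1}\partial_sg_j(s_j,t_j)\to\frac d4(e_+-e_-).
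\end{equation}
\end{lemma}

\begin{proof}
(a) Maximizing over the internal spins reduces $A$ and $B$ to functions of cavity spins. By continuity we may take these rational. Attaching $A$ to random cavities of $\cG_j$ turns them into one object. By stability, attaching $B$ afterwards changes the maximal energy by $\mu(B)+o(1)$ in mean.

(b) Join a new vertex to $d-1$ random cavities, with signs of mean $s_j$. This changes the maximal energy by $\mu(\kappa)+o(1)$ in mean. By stability, the result is close in total variation to $\cG_j$, with the new vertex as a random cavity. Now join this vertex by an edge to the root of $A$, or to another cavity.

For \eqref{deriv}, note that $2\partial_tg_j$ is, up to $o(1)$, the mean effect of two additional ordinary vertices. Couple the two models by deleting these vertices and pairing the loose half-edges uniformly. The maxima differ by a bounded amount. With probability $1-o(1)$, the two models arise from a common one by attaching to $2d$ random cavities either two vertices of degree $d$, or $d$ edges. By stability and (a), the mean effect tends to $2\mu(z^d)-d\,e(s_c)$. Similarly, $\partial_sg_j$ is half the expected sum over all edges of the effect of changing the sign from $-1$ to $+1$. There are about $dt_j/2$ edges, and for a random edge the mean effect tends to $e_+-e_-$.
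\end{proof}

\begin{lemma}[Positivity]\label{lem-pos}
If $X$ has mass zero, then
\[
\mu(X\,Q_{-1}X)\le0,\qquad \mu(X\,QX)\le0,\qquad \|X\|^2:=-\mu(X\bar X)\ge0 .
\]
\end{lemma}

\begin{proof}
Write $X=\sum_i\alpha_iA_i$, and attach $k$ disjoint copies of every $A_i$ to the landscape. If $u\ne v$ are the roots of copies of $A_i$ and $A_l$, Lemma \ref{lem-cav}(a) gives
\[
\E[\Delta^a_{uv}]=\mu(A_i\,Q_aA_l)-\mu(A_i)-\mu(A_l).
\]
Test the first two matrices of Lemma \ref{lem-edge} on the vector that equals $\alpha_i/k$ at each copy of $A_i$. Its entries sum to zero, and the diagonal contributes $O(1/k)$. Letting $k\to\infty$ gives $\mu(X\,Q_{-a}X)\le0$ and $\mu(X\,QX)\le0$. For large $a$ we have $\mu(A_i\,Q_{-a}A_l)=a+\mu(A_i\bar A_l)$, which gives the last claim.
\end{proof}

Taking $X=\kappa-\bar\kappa$ and using Lemma \ref{lem-cav}(b), we get
\begin{equation}\label{epm}
2(e_+-e_-)=-\mu\big((\kappa-\bar\kappa)\,Q_{-1}(\kappa-\bar\kappa)\big)\ge0 .
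\end{equation}

We call $X$ {\em null} if it has mass zero and $\mu(XA)=\mu(X)$ for every gadget $A$. Null elements form an ideal, which is preserved by $Q$ because of \eqref{sym}. If $X$ has mass zero and $\|X\|=0$, then $X$ is null, by the Cauchy--Schwarz inequality for $X$ and $\bar A-1$. By Lemma \ref{lem-cav}(b), $Q\kappa-x$ is null.

For $\pi$ of mass one, define
\[
\cP(\pi)=\mu\big((Q\pi)^d\big)-\frac d2\,\mu(\pi\,Q\pi).
\]
Adding a null element $X$ to $\pi$ adds $d\mu(X)$ to both terms, so it does not change $\cP(\pi)$. Lemma \ref{lem-cav}(b) gives
\begin{equation}\label{Pk}
\cP(\kappa)=\mu(x^d)-\frac d2e(0).
\end{equation}
The next lemma is a version of the bounds of \cite{FL,PT,ASS}.

\begin{lemma}[Variational bound]\label{lem-var}
Every mixture $\pi$ satisfies $\cP(\pi)\ge\varphi$.
\end{lemma}

\begin{proof}
Let $n$ be even and let $L\ge2$ be an integer. Attach $Ldn$ independent samples of $\pi$ to the landscape, and give each root one half-edge. As a second group, take the half-edges of $n$ new vertices of degree $d$. Use fair signs. By Lemma \ref{lem-cav}(a), pairing the groups separately gives expected maximum $f_n(0)+\frac{Ldn}2\mu(\pi\,Q\pi)$.

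In the joint pairing, the expected number of edges with both ends at new vertices is at most $dn/L$. After switching these edges away we have $n$ disjoint stars and $(L-1)dn/2$ joined pairs of gadgets. The expected maximum is therefore
\[
n\,\mu\big((Q\pi)^d\big)+\frac{(L-1)dn}2\,\mu(\pi\,Q\pi)+O(n/L).
\]
Apply Lemma \ref{lem-merge}, divide by $n$, and let $n\to\infty$ and then $L\to\infty$.
\end{proof}

\subsection{Symmetry at the critical value}

\begin{proposition}[The limit is a symmetric minimizer]\label{prop-sym}
There is an admissible sequence whose landscape satisfies
\begin{equation}\label{symm}
\mu(A\delta)=0\ \text{ for every gadget }A,\qquad\text{and}\qquad \cP(x^{d-1})=\varphi .
\end{equation}
\end{proposition}

\begin{proof}
Since $\mu(\delta)=0$, it suffices to show that $\delta$ is null and that $\cP(\kappa)=\varphi$.

\smallskip
\noindent{\bf Step 1: An identity in degrees three and four.} Let $d\in\{3,4\}$ and $s_j=s_c+\eta_j$. Since $\liminf_t g_j(s_j,t)/t=\underline\varphi(s_j)$, there is $t_j\ge n_j$ with $\partial_tg_j(s_j,t_j)\le\underline\varphi(s_j)+1/j$. By \eqref{deriv},
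\begin{equation}\label{upper}
\mu(z^d)-\frac d2e(s_c)\le\varphi .
\end{equation}
Lemma \ref{lem-cav}(b) gives $e(s_c)-e(0)=\mu(z^{d-1}\delta)$. By \eqref{Pk}, the left side of \eqref{upper} equals
\[
\cP(\kappa)+\mu\Big(z^d-x^d-\frac d2z^{d-1}\delta\Big).
\]
Expand $z=x+\delta$. By \eqref{sym}, $\mu$ vanishes on the terms that are odd in $\delta$. The even terms are
\begin{align*}
3x\delta^2-\tfrac32\cdot2x\delta^2&=0 &&(d=3),\\
6x^2\delta^2+\delta^4-2(3x^2\delta^2+\delta^4)&=-\delta^4 &&(d=4).
\end{align*}
Now $-\mu(\delta^4)=\|\delta^2\|^2\ge0$, and $\cP(\kappa)\ge\varphi$ by Lemma \ref{lem-var}. So $\cP(\kappa)=\varphi$ in both cases, and $\delta^2$ is null when $d=4$.

\smallskip
\noindent{\bf Step 2: Conclusion in degrees three and four.} Put $h=h_1$. We claim that
\begin{equation}\label{field}
\mu\big(\delta^2(h+\bar h-2)\big)=0 .
\end{equation}
For $d=4$ this follows from Step 1. For $d=3$, let $Y=x^2-z^2=-2x\delta-\delta^2$. Then $\kappa+\vep Y$ is a mixture for $\vep\in[0,1]$. Since $\kappa$ minimizes $\cP$ over mixtures and $Q\kappa-x$ is null,
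\[
0\le\frac{\rm d}{{\rm d}\vep}\cP(\kappa+\vep Y)\Big|_{\vep=0}=3\mu\big(((Q\kappa)^2-\kappa)\,QY\big)=3\mu(Y\,QY).
\]
By Lemma \ref{lem-pos} we get $\mu(Y\,QY)=0$, and then $\mu(Y\,Q(h-1))=0$ by Cauchy--Schwarz. As $\max_{\sigma'}(\pm\sigma\sigma'+\sigma')=1\pm\sigma$, this reads $\mu(Y(h+\bar h-2))=0$. The term containing $x\delta$ vanishes by \eqref{sym}, and \eqref{field} follows.

Since $h\bar h=1$, equation \eqref{field} says that $\|\delta(h-1)\|=0$. So $\delta(h-1)$ is null. Multiplying it by $\delta(h+1)$, which has mass zero, gives $\mu(\delta^2)=\mu(\delta^2h^2)$. A root with field $2$ and two edges can always be set to $+1$. By Lemma \ref{lem-cav}(a), $\mu(h^2c_Jc_{J'})$ is therefore a function of $J$ plus a function of $J'$, and so $\mu(\delta^2h^2)=0$. Hence $\|\delta\|^2=\mu(\delta^2)=0$, and $\delta$ is null.

\smallskip
\noindent{\bf Step 3: General degrees.} Let $d\ge5$. By \eqref{cont}, \eqref{deriv} and \eqref{epm}, there are positive $\vep_j\to0$ such that
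\[
\overline\varphi(s_c+2\eta_j)-\varphi\le\vep_j\eta_j,\qquad t^{-1}\partial_sg_j\ge-\vep_j\ \text{ on }I_j\times[n_j,\infty).
\]
As $T\to\infty$, the average of $\partial_tg_j+\vep_j^{-1/2}t^{-1}\partial_sg_j$ over $I_j\times[n_j,T]$ has upper limit at most $\varphi+\vep_j\eta_j+\vep_j^{1/2}$. So this function is at most $\varphi+o(1)$ along some admissible sequence. Since $|\partial_tg_j|\le C$, we obtain both \eqref{upper} and $e_+=e_-$.

By \eqref{epm} and Cauchy--Schwarz, $\mu((A-1)\,Q_{-1}(\kappa-\bar\kappa))=0$ for every gadget $A$. By Lemma \ref{lem-cav}(b) this says that $\mu(Ac_-)=\mu(Ac_+)$, so $\delta$ is null. The left side of \eqref{upper} then equals $\cP(\kappa)$, and Lemma \ref{lem-var} gives $\cP(\kappa)=\varphi$.
\end{proof}

We fix this admissible sequence for the rest of the paper.

\section{Ground states on the limiting tree}\label{sec-tree}

\subsection{The local limit}
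Let $\sigma$ be a uniform ground state of $\cG_j$, and let $o,o'$ be independent uniform ordinary vertices. For a vertex set $B$ and $\xi\in\{\pm1\}^B$, let $\cE_B(\xi)$ be the maximal energy with the spins of $B$ fixed to $\xi$, minus the unrestricted maximum. Pass to a subsequence along which the neighborhoods of $o$ and $o'$ converge in law, together with $J$, $\sigma$ and the functions $\cE_B$. The limit lives on two $d$-regular trees $\mathbb T\ni o$ and $\mathbb T'\ni o'$. It has the following properties.

\begin{itemize}
\item[(L1)] The mass transport principle \cite{AL} holds on each tree, with the data on the other tree carried along. This is because $o$ and $o'$ are independent and uniform.
\item[(L2)] Let $B$ be a finite subtree, or the union of one from each tree. Form a gadget by attaching each edge that leaves $B$ to its own cavity, and give all edges i.i.d.\ signs with mean $s_c$. Add $\cE$, maximize over the cavity spins, and subtract the overall maximum. By stability, the result has the law of $\cE_B$, jointly with the signs inside $B$.
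\item[(L3)] If $\xi,\xi'\in\{\pm1\}^B$ agree at all vertices with a neighbor outside $B$, then $\cE_B(\xi)-\cE_B(\xi')$ is the difference of their energies on the edges inside $B$.
\end{itemize}

Let $\cS$ be the set of $\xi\in\{\pm1\}^{\mathbb T}$ such that $\cE_B(\xi|_B)=0$ for all finite $B\subset\mathbb T$. It is closed and contains $\sigma$. By consistency and compactness, its projection on $B$ is $\{\cE_B=0\}$. Everything defined below for $\mathbb T$ is defined in the same way for $\mathbb T'$.

Define $\chi$ on both trees by $\chi_u\chi_v=J_{uv}$ on each edge, where $\chi_o,\chi_{o'}$ are fair signs independent of everything else. On one tree, $\E[\chi_u\chi_v]=s_c^{{\rm dist}(u,v)}$.

\begin{lemma}[Gauge invariance]\label{lem-gauge}
The family $\widehat\cE_B(\xi)=\cE_B(\chi\xi)$ is independent of $\chi$.
\end{lemma}

\begin{proof}
Take $B$ as in (L2), and condition on $\chi|_B$. For any function $\phi$ on $\{\pm1\}^B$, the number $\E[\max(\cE_B+\phi)]$ is a difference of two values of $\mu$. By \eqref{symm}, it does not change when the signs of the edges leaving $B$ are replaced, one at a time, by fair signs.

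These numbers determine the law of $\cE_B$. Indeed, $\max\cE_B=0$, and the right derivative in $\phi(\xi)$ is
\[
\pp\big(\cE_B(\xi')-\cE_B(\xi)\le\phi(\xi)-\phi(\xi')\text{ for all }\xi'\big).
\]
So we may take the outgoing signs to be fair. The substitution $\xi\mapsto\chi\xi$ keeps them fair and makes all signs inside $B$ positive. Hence the conditional law of $\widehat\cE_B$ does not depend on $\chi|_B$.
\end{proof}

\subsection{Implications}

\begin{lemma}[Splicing]\label{lem-splice}
Almost surely the following holds. If $\xi,\xi'\in\cS$ agree at $v$, then the configuration equal to $\xi$ on one component of $\mathbb T\setminus\{v\}$ and to $\xi'$ elsewhere lies in $\cS$.
\end{lemma}

\begin{proof}
Take a finite subtree $B\ni v$ and its gadget from (L2), with the signs fixed. Fixing the spin at $v$ to a value $a$ splits the gadget as $A\oplus A'$, where $A$ comes from the chosen component. Let $\cM$ be the projection on $B\setminus\{v\}$ of the set of maximizers of $\cE+A\oplus A'$.

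Let $\psi$ and $\psi'$ be indicators of given configurations on the two parts of $B\setminus\{v\}$. By Lemma \ref{lem-cav}(a), the effects on $\mu$ of adding $\vep\psi$ and $\vep\psi'$ are additive. Letting $\vep\searrow0$ gives
\[
\E\Big[\max_{\cM}\psi+\max_{\cM}\psi'-\max_{\cM}(\psi+\psi')\Big]=0 .
\]
The integrand is nonnegative, so $\cM$ is almost surely a product set. Finally, $\{\xi\colon\cE_B(\xi)=0,\ \xi_v=a\}$ is either empty or equal to $\{a\}\times\cM$.
\end{proof}

By repeated splicing, $\xi\in\cS$ if and only if on each edge $\xi$ agrees with some element of $\cS$. Thus $\cS$ is the solution set of a 2-SAT formula, and we use the corresponding language.

A vertex is {\em soft} if its spin takes both values on $\cS$. A {\em literal} is a pair $\ell=(v,a)$ with $v$ soft and $a=\pm1$. It is {\em true} in $\xi$ if $\xi_v=a$, and $\neg\ell=(v,-a)$. Write $\ell\Rightarrow\ell'$ if $\ell'$ is true in every element of $\cS$ in which $\ell$ is true. Put $\Out(\ell)=\{\ell'\colon\ell\Rightarrow\ell'\}$. This set has at most one literal at each vertex. The {\em move} of $\ell$ changes a configuration by making all literals of $\Out(\ell)$ true.

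\begin{lemma}[Chains and moves]\label{lem-move}
{\rm(a)} An implication between literals at distance $k\ge1$ factors as a unique chain $\ell_0\Rightarrow\dots\Rightarrow\ell_k$ along the path between them. {\rm(b)} Moves map $\cS$ into $\cS$.
\end{lemma}

\begin{proof}
(a) Let $w$ be an inner vertex of the path. The values at $w$ compatible with $\ell_0$, and those compatible with $\neg\ell_k$, form two nonempty sets. They are disjoint by Lemma \ref{lem-splice}. So there is a unique literal $\ell$ at $w$ with $\ell_0\Rightarrow\ell\Rightarrow\ell_k$. Now use induction.

(b) Apply the move of $\ell$ to $\xi\in\cS$. It suffices to check an edge $uv$ such that $\Out(\ell)$ has a literal $\ell'$ at $u$ and none at $v$. If $\ell'$ were incompatible with $\xi_v$, then $v$ would be soft and $(v,-\xi_v)\in\Out(\ell)$, a contradiction.
\end{proof}

Let $N_k$ be the expected number of pairs $\ell\Rightarrow\ell'$ with $\ell$ at $o$ and $\ell'$ at distance $k$ from $o$. The next lemma is a rigorous counterpart of the stability conditions of the cavity method \cite{MPR}.

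\begin{lemma}[Few long implications]\label{lem-few}
For all $L\ge1$, $\sum_{k=L+1}^{2L}N_k\le\sum_{k=1}^LN_k$. In particular, $\liminf_kN_k<\infty$.
\end{lemma}

\begin{proof}
Let $\pi=x^{d-1}$. By Proposition \ref{prop-sym}, $\cP(\pi)=\varphi$ and $Q\pi-x$ is null. For $a>0$ put
\[
D_0=\pi\cdot\big(\tfrac12(h_a+h_{-a})-1\big),\qquad D_{i+1}=(d-1)x^{d-2}\,QD_i,\qquad D=\sum_{i=0}^{L-1}D_i .
\]
By induction, $(d-1)^{-i}D_i+\pi$ is a mixture plus a null element. So the same is true of $\pi+\vep D$ for small $\vep>0$, and $\cP(\pi+\vep D)\ge\cP(\pi)$ by Lemma \ref{lem-var}. The coefficient of $\vep$ in $\cP(\pi+\vep D)$ vanishes. The coefficient of $\vep^2$ is therefore nonnegative:
\begin{equation}\label{second}
0\le\binom d2\mu\big(x^{d-2}(QD)^2\big)-\frac d2\mu(D\,QD)=\frac d2\,\mu\big((D_L-D_0)\,QD\big).
\end{equation}

Let $k=i+l+1$. The gadgets in $D_i\,QD_l$ are paths $v_0,\dots,v_k$, completed to degree $d$ by cavities, with fair signs and with fields $0$ or $\pm a$ at the two ends. As $a\searrow0$, $a^{-1}\mu(D_i\,QD_l)$ tends to
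\[
\frac{(d-1)^{k-1}}4\sum_{\alpha,\alpha'=\pm1}\E\Big[\max_{\xi\in\cS}(\alpha\xi_{v_0}+\alpha'\xi_{v_k})-\max_{\xi\in\cS}\alpha\xi_{v_0}-\max_{\xi\in\cS}\alpha'\xi_{v_k}\Big].
\]
Here we used the proof of Lemma \ref{lem-gauge}: the sum is gauge invariant, so its mean is the same for fair signs and for signs with mean $s_c$. The bracket equals $-2$ if both ends are soft and $(v_0,\alpha)\Rightarrow(v_k,-\alpha')$, and it is zero otherwise. The limit is thus $-N_k/(2d)$. Inserting this in \eqref{second} proves the first claim. Iterating it gives $\sum_{k\le2^m}N_k\le2^mN_1$, which proves the second.
\end{proof}

Let $U$ be the set of soft vertices at which both literals have infinite $\Out$. We will leave these spins unchanged, so we need to know that they carry no magnetization.

\begin{lemma}[Infinite clusters are balanced]\label{lem-U}
For every bounded function $Y$ of the data on $\mathbb T'$, we have $\E[\sigma_o\one_{\{o\in U\}}Y]=0$.
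\end{lemma}

\begin{proof}
Call an implication $\ell\Rightarrow\ell'$ between adjacent vertices of $U$ a {\em switch} if $\ell$ is false and $\ell'$ is true in $\sigma$. We first show that there are no switches.

Given a switch, $\Out(\ell')$ does not contain $\ell$, which is false. It does not contain $\neg\ell$ either, since then $\ell\Rightarrow\neg\ell$. By Lemma \ref{lem-move}(a), $\Out(\ell')$ lies on one side of the edge, and it reaches every distance. The same holds for $\Out(\neg\ell)$ on the other side. So for all $0\le i<k$, the switch is the step $\ell_i\Rightarrow\ell_{i+1}$ of some chain of length $k$. A chain contains at most one switch, since a true literal implies only true literals. By mass transport,
\[
k\,\pp(\text{a switch starts at }o)\le N_k\qquad\text{for all }k .
\]
By Lemma \ref{lem-few}, this probability is zero.

Join two adjacent vertices of $U$ when there is an implication between them. Every component of the resulting graph is infinite. Indeed, a literal $\ell_0$ at a vertex of $U$ starts an infinite chain $\ell_0\Rightarrow\ell_1\Rightarrow\cdots$, and this chain stays in $U$ because $\neg\ell_i\Rightarrow\neg\ell_0$. As there are no switches, $(u,a)\Rightarrow(v,a')$ on an edge of this graph forces $\sigma_u\sigma_v=aa'$. Hence the graph, and the products $\sigma_u\sigma_v\chi_u\chi_v$ for $u,v$ in the same component, are determined by $\widehat\cE$.

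Let $(X_i)$ be the walk from $o$ that picks a uniform neighbor in $\mathbb T$, and moves there only if the edge belongs to this graph. Its transition probabilities are symmetric, so (L1) gives
\[
\E[\sigma_o\one_{\{o\in U\}}Y]=\E\Big[\one_{\{o\in U\}}Y\,\frac1k\sum_{i=1}^k\sigma_{X_i}\Big].
\]
By Lemma \ref{lem-gauge},
\[
\big|\E[\one_{\{o\in U\}}\sigma_{X_i}\sigma_{X_l}]\big|\le\E\big[\one_{\{o\in U\}}s_c^{{\rm dist}(o,X_{|i-l|})}\big].
\]
On an infinite component the distance tends to infinity in probability as $|i-l|\to\infty$. Since $s_c<1$, the average of $\one_{\{o\in U\}}\sigma_{X_i}$ tends to zero in $L^2$.
\end{proof}

\subsection{Free spins}
A {\em core} is a single vertex if $d$ is even, and the two ends of an edge of sign $+1$ if $d$ is odd. An even number of edges leave the core from each of its vertices. Let $2r$ be their total number. A core is {\em free} if, in every element of $\cS$, its spins agree and exactly $r$ of these edges are satisfied.

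By (L3), flipping a free core maps $\cS$ to itself. So the vertices of a free core are soft, distinct free cores are disjoint, and there is no implication between a free core and its complement.

\begin{lemma}[Free cores exist]\label{lem-free}
The probability $p$ that $o$ lies in a free core is positive.
\end{lemma}

\begin{proof}
Call a configuration $\tau$ on a finite set of cavities {\em cheap} if $\cE(\tau)\ge-2r$. Restrictions of cheap configurations are cheap.

\smallskip
\noindent{\bf Step 1: Few configurations are cheap.} Suppose that almost surely all configurations are cheap. Then $\max A-2r\le\mu(A)\le\max A$ for every gadget. Applying this to $A\oplus\dots\oplus A$ gives $\mu(A)=\max A$. Then \eqref{Pk} gives $\varphi=d/2$, contradicting \eqref{frus}.

So for some $k$, a block of $k$ cavities has a configuration that is not cheap with positive probability. For disjoint blocks these events are exchangeable. By de Finetti's theorem their frequency converges to a random variable $\rho$ with $\pp(\rho>0)>0$. On $\{\rho>0\}$, the fraction of cheap configurations on $2K$ cavities is exponentially small in $K$. On this event, their number is therefore $o\big(\binom{2K}K\big)$ in probability as $K\to\infty$.

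\smallskip
\noindent{\bf Step 2: No split pairs.} Let $B$ consist of a vertex ($d$ even) or an edge ($d$ odd), which will be the core, and all vertices within distance $R$ of it. Use the gadget from (L2). There are $2r(d-1)$ vertices at distance two from the core. Each of them, with its descendants, forms a {\em limb} attached to $K$ cavities, where $K\to\infty$ as $R\to\infty$.

Let $\tau^*$ be a uniform maximizer of $\cE$ on all these cavities. Call two limbs {\em split} if some cheap configuration equals $\tau^*$ on the cavities of the first and $-\tau^*$ on those of the second. By exchangeability, the division of these $2K$ cavities into two halves is uniform. So the probability that the two limbs are split, while their cavities have at most $\vep\binom{2K}K$ cheap configurations, is at most $\vep$. By Step 1, we can fix $R$ such that with positive probability no two limbs are split.

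\smallskip
\noindent{\bf Step 3: Choice of the signs.} The signs of the gadget are independent of $(\cE,\tau^*)$, and $s_c<1$. So with positive probability no two limbs are split and the following also holds. The all-plus configuration on $B$, together with $\tau^*$, satisfies all edges except half of the edges leaving the core at each of its vertices. We show that the core is then free.

Any maximizer $(\xi,\tau)$ of $\cE$ plus the gadget has at most $r$ unsatisfied edges, and $\tau$ is cheap. Group the $2r$ edges leaving the core into $r$ paths of length two, each with one edge of either sign. Suppose that both edges of such a path are satisfied. Then $\xi$ has opposite values at its ends $w$ and $w'$. If the branches below $w$ and $w'$ each had at most one unsatisfied edge, each would contain a fully satisfied limb, including its edge to $w$ or $w'$ and its edges to the cavities. These two limbs would be split.

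So each path either contains an unsatisfied edge, or has at least two in its branches. There are at most $r$ in total. Hence there is exactly one on each path and none elsewhere, and the core is free.
\end{proof}

\section{Balancing a ground state: Proof of Theorems \ref{thm-main}, \ref{thm-crit} and \ref{thm-gen}}\label{sec-bal}

The gap in \eqref{gap} may be an arbitrarily small fraction of $n$. We must therefore balance a ground state of $\cG_j$ without losing any energy.

\begin{proposition}[Nearly balanced ground states]\label{prop-bal}
There is a constant $M$ such that, for all large $j$ in the subsequence, with probability at least $p/2$ the model $\cG_j$ has a ground state whose spins at the ordinary vertices sum to at most $M$ in absolute value.
\end{proposition}

\begin{proof}
{\bf Step 1: Two target configurations on the tree.} We use a local version of the ordering rule for solving 2-SAT \cite{APT}. Give all pairs $(v,a)$ i.i.d.\ exponential weights, and let $W(\ell)\in(0,\infty]$ be the total weight of $\Out(\ell)$. Fix a sign $\pm$. In a free core, call the literal $(v,\pm)$ {\em preferred}. Outside the free cores, call $\ell$ preferred if $W(\ell)<W(\neg\ell)$.

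Almost surely every soft vertex outside $U$ has exactly one preferred literal, and this literal has finite $\Out$. Vertices of $U$ have none. Preferred literals imply only preferred literals. This is clear in a free core, and outside the free cores $\ell\Rightarrow\ell'$ gives
\[
W(\ell')\le W(\ell)<W(\neg\ell)\le W(\neg\ell').
\]
Let $\sigma^\pm$ be obtained from $\sigma$ by making all preferred literals true. Then $\frac12(\sigma^+_v-\sigma^-_v)$ is the indicator that $v$ lies in a free core. Put $m_v=\frac12(\sigma^+_v+\sigma^-_v)$. We claim that
\begin{equation}\label{mzero}
\E[m_om_{o'}]=0 .
\end{equation}
On $U$ we have $m=\sigma$. By Lemma \ref{lem-U}, applied on each tree, the part of the expectation where $o\in U$ or $o'\in U$ vanishes. Off $U$, the value $m_o$ is a function of $J$, $\cS$ and the weights. It changes sign when $\cS$ is replaced by $-\cS$ and the two weights at each vertex of $\mathbb T$ are exchanged. This operation corresponds to replacing $\chi$ by $-\chi$ on $\mathbb T$. By Lemma \ref{lem-gauge}, it preserves the joint law with the signs, solution set and weights on $\mathbb T'$. This proves \eqref{mzero}.

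\smallskip
\noindent{\bf Step 2: A local procedure.} Let $B_R(v)$ be the ball of radius $R\ge3$ around $v$. Call a literal $\ell$ at $v$ {\em certified} in either of two cases:
\begin{itemize}
\item $v$ lies in a free core and $\ell=(v,\pm)$;
\item $v$ lies in no free core, $\Out(\ell)$ has no literal at distance $R$, and inside $B_R(v)$ the weight of $\Out(\ell)$ is less than that of $\Out(\neg\ell)$.
\end{itemize}
This depends only on the signs, the weights and the projection of $\cS$ in $B_R(v)$. By Lemma \ref{lem-move}(a), a certified literal is preferred and its $\Out$ lies in $B_{R-1}(v)$. Every preferred literal is certified for all large $R$.

Choose $\zeta_j\searrow0$ so slowly that the sets $\{\cE_B\ge-\zeta_j\}$ of $\cG_j$ converge in law to the sets $\{\cE_B=0\}$ of the limit, jointly with $J$ and $\sigma$. On $\cG_j$, define certified literals at $v$ and their moves by the same rules, with $\{\cE_{B_R(v)}\ge-\zeta_j\}$ in place of the projection of $\cS$. We do this only when $B_R(v)$ is a regular tree of ordinary vertices.

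Color the vertices of $\cG_j$, with a number of colors that depends only on $d$ and $R$, so that vertices of the same color are at distance more than $2R+1$. Start from $\sigma$ and go through the colors. At each vertex with a certified literal, make the move {\em if it leaves the energy unchanged}. Call the result $\sigma^{\pm,R}$. Every configuration visited is an exact ground state of $\cG_j$.

The value $\sigma^{\pm,R}_o$ depends only on the data within a bounded distance of $o$. The signs, spins and sets in this region take finitely many values, so they converge in total variation. For data that occur in the limit, no move is rejected, by Lemma \ref{lem-move}(b) and (L3). For such data, and whatever the coloring, the procedure only makes preferred literals true. It therefore returns $\sigma_o^\pm$, unless $o$ has a preferred literal that is not certified. The probability of this exception tends to zero as $R\to\infty$. The same holds jointly at $o$ and $o'$.

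\smallskip
\noindent{\bf Step 3: Crossing zero.} Let $\bar m$ and $\bar\rho$ be the averages of $\frac12(\sigma^{+,R}+\sigma^{-,R})$ and $\frac12(\sigma^{+,R}-\sigma^{-,R})$ over the ordinary vertices of $\cG_j$. By Step 2 and \eqref{mzero},
\[
\lim_{R\to\infty}\limsup_{j\to\infty}\Big(\E[\bar m^2]+\big|\E[\bar\rho]-p\big|\Big)=0 .
\]
Since $p>0$ by Lemma \ref{lem-free}, we can fix $R$ such that $\E[\bar\rho-|\bar m|]\ge p/2$ for large $j$. Then $\bar\rho>|\bar m|$ with probability at least $p/2$. On this event the magnetizations $\bar m\pm\bar\rho$ of $\sigma^{\pm,R}$ have opposite signs. These two configurations are joined, through $\sigma$, by a sequence of ground states in which consecutive terms differ in at most $M=d^{R+1}$ spins. One of these ground states has the required property.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-crit}]
Let $N$ be the number of ordinary vertices of $\cG_j$. Delete the objects and pair the loose half-edges, to obtain $\CM_N(d)$ with signs of mean $s_j$. With probability $1-o(1)$ we have $N\ge n_j/2$ and $\Lambda_j\le\sqrt N$. Flipping at most $M$ spins balances the ground state from Proposition \ref{prop-bal}. So for large $j$, with probability at least $p/3$,
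\[
N\ge n_j/2\qquad\text{and}\qquad \max_\sigma H(\sigma)-\max_{\sigma\text{ balanced}}H(\sigma)\le2\Lambda_j+2dM\le3\sqrt N .
\]
Hence there is $n\ge n_j/2$ for which this difference is at most $3\sqrt n$ with probability at least $p/3$ on $\CM_n(d)$. The difference has variance at most $Cn$. Chebyshev's inequality gives
\[
f_n(s_j)-b_n(s_j)\le\big(3+\sqrt{3C/p}\big)\sqrt n .
\]
For large $j$ this contradicts \eqref{gap}. So \eqref{hyp} is false, and \eqref{gain} holds for every $s\in(s_c,1]$.

Now let $0\le s\le s_c$. With fair signs, the law of $J$ is invariant under $J_{uv}\mapsto\xi_uJ_{uv}\xi_v$ for every $\xi$. A uniform ground state is therefore uniformly distributed on $\{\pm1\}^n$, and $b_n(0)\ge f_n(0)-C\sqrt n$. By Lemma \ref{lem-mono}, $f_n(0)-C\sqrt n\le b_n(s)\le f_n(s)$. Since $\underline\varphi(s)=\varphi$, we get $\liminf_nb_n(s)/n=\varphi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-main}]
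By Lemma \ref{lem-mono}, $\limsup_nf_n(-1)/n\le\varphi$. Since $s_c<1$, \eqref{gain} holds at $s=1$. Hence there is $\vep>0$ such that $b_n(1)-f_n(-1)\ge4\vep n$ for infinitely many $n$. We can take these $n$ even, since both sequences have bounded increments. The claim for $\CM_n(d)$ follows from \eqref{cuts} and concentration. Conditioning on simplicity gives the claim for the uniform $d$-regular graph.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-gen}]
The assumption $d\in\{3,4\}$ was used only in Steps 1 and 2 of the proof of Proposition \ref{prop-sym}. Under \eqref{cont}, Step 3 of that proof replaces them.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ASS} M. Aizenman, R. Sims and S. L. Starr. Extended variational principle for the Sherrington--Kirkpatrick spin-glass model. {\em Phys. Rev. B} 68 (2003), 214403.

\bibitem{AL} D. Aldous and R. Lyons. Processes on unimodular random networks. {\em Electron. J. Probab.} 12 (2007), 1454--1508.

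\bibitem{ArL} P. M. Aronow and P. Lopatto. Maximum cut and maximum bisection in random regular graphs. arXiv:2609.19057.

\bibitem{APT} B. Aspvall, M. F. Plass and R. E. Tarjan. A linear-time algorithm for testing the truth of certain quantified Boolean formulas. {\em Inform. Process. Lett.} 8 (1979), 121--123.

\bibitem{Ban} A. S. Bandeira. Bisections of large random sparse regular graphs (Problems 32 and 33). {\em Randomstrasse 101}, February 2026.

\bibitem{Can} V. H. Can. Annealed limit theorems for the Ising model on random regular graphs. arXiv:1701.08639.

\bibitem{CGGH} V. H. Can, C. Giardin\`a, C. Giberti and R. van der Hofstad. Annealed Ising model on configuration models. arXiv:1904.03664.

\bibitem{CKR} T. Castellani, F. Krzakala and F. Ricci-Tersenghi. Spin glass models with ferromagnetically biased couplings on the Bethe lattice: analytic solutions and numerical simulations. {\em Eur. Phys. J. B} 47 (2005), 99--108.

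\bibitem{CLMS} A. Coja-Oghlan, P. Loick, B. F. Mezei and G. B. Sorkin. The Ising antiferromagnet and max cut on random regular graphs. arXiv:2009.10483.

\bibitem{CP} A. Coja-Oghlan and W. Perkins. Spin systems on Bethe lattices. {\em Comm. Math. Phys.} 372 (2019), 441--523.

\bibitem{DM} A. Dembo and A. Montanari. Ising models on locally tree-like graphs. {\em Ann. Appl. Probab.} 20 (2010), 565--592.

\bibitem{DMS} A. Dembo, A. Montanari and S. Sen. Extremal cuts of sparse random graphs. {\em Ann. Probab.} 45 (2017), 1190--1217.

\bibitem{FL} S. Franz and M. Leone. Replica bounds for optimization problems and diluted spin systems. {\em J. Stat. Phys.} 111 (2003), 535--564.

\bibitem{GPY} R. Gheissari, W. Perkins and C. Yap. Fixed-magnetization Ising on random graphs up to reconstruction. arXiv:2511.16620.

\bibitem{Huang} B. Huang. Convergence of maximum bisection ratio of sparse random graphs. {\em Electron. Commun. Probab.} 23 (2018), paper 51. arXiv:1802.01619.

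\bibitem{LM} L. Lichev and D. Mitsche. On the minimum bisection of random 3-regular graphs. {\em Electron. J. Combin.} 30(2) (2023), P2.40.

\bibitem{MP} M. M\'ezard and G. Parisi. Mean-field theory of randomly frustrated systems with finite connectivity. {\em Europhys. Lett.} 3 (1987), 1067--1074.

\bibitem{MPR} A. Montanari, G. Parisi and F. Ricci-Tersenghi. Instability of one-step replica-symmetry-broken phase in satisfiability problems. {\em J. Phys. A} 37 (2004), 2073--2091.

\bibitem{Pan} D. Panchenko. Spin glass models from the point of view of spin distributions. {\em Ann. Probab.} 41 (2013), 1315--1361.

\bibitem{PT} D. Panchenko and M. Talagrand. Bounds for diluted mean-fields spin glass models. {\em Probab. Theory Related Fields} 130 (2004), 319--336.

\bibitem{Sal} J. Salez. The interpolation method for random graphs with prescribed degrees. {\em Combin. Probab. Comput.} 25 (2016), 436--447.

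\bibitem{WS} K. Y. M. Wong and D. Sherrington. Graph bipartitioning and spin glasses on a random network of fixed finite valence. {\em J. Phys. A} 20 (1987), L793--L799.

\bibitem{Wor} N. C. Wormald. Models of random regular graphs. In {\em Surveys in Combinatorics 1999}, Cambridge University Press, 239--298.

\bibitem{ZB} L. Zdeborov\'a and S. Boettcher. A conjecture on the maximum cut and bisection width in random regular graphs. {\em J. Stat. Mech.} (2010), P02020. arXiv:0912.4861.

\end{thebibliography}

\end{document}
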